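\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\tTh}{\widetilde\Theta}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\title{Asymptotically optimal packings of Hamilton cycles\\ in tough graphs and their random subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Christoph, Hunter and Sudakov proved that polylogarithmic toughness forces an almost spanning cycle. We show that a non-complete $t$-tough graph on $n$ vertices contains $(1/2-o(1))t$ edge-disjoint Hamilton cycles once $t$ exceeds a fixed power of $\log n$. The constant $1/2$ is best possible.

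We also find the optimal constants under random sampling. If each vertex is kept with probability $p$ and $p^2t=\omega(\log^3n)$, then the resulting graph is $(1-o(1))p^2t$-tough with high probability. If moreover each edge is kept with probability $q$ and $p^2qt$ exceeds a fixed power of $\log n$, then $(1/2-o(1))p^2qt$ edge-disjoint Hamilton cycles remain.
\end{abstract}

\section{Introduction}
A sufficient condition for Hamiltonicity often forces much more than one Hamilton cycle. Two standard ways to measure the surplus are to count edge-disjoint Hamilton cycles, and to ask how many can still be found after vertices or edges are deleted at random. We answer both questions asymptotically for graphs of at least polylogarithmic toughness.

\subsection{Packing Hamilton cycles}
A graph is \emph{$t$-tough} if, for all $k\geq2$, one has to delete at least $tk$ vertices to leave $k$ components. Chv\'atal~\cite{Chv} conjectured in 1973 that some constant toughness implies Hamiltonicity. Enomoto, Jackson, Katerinis and Saito~\cite{EJKS} showed that non-complete $2k$-tough graphs have $2k$-regular spanning subgraphs. It is natural to hope for $k$ edge-disjoint Hamilton cycles, but this fails for $k=1$ by a construction of Bauer, Broersma and Veldman~\cite{BBV}. For packings of spanning trees with small degrees in tough graphs, see Hasanvand~\cite{Has}.

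Recent progress on a single cycle has been fast. Segal and Verstraete~\cite{SV} found cycles of polynomial length in $15$-tough graphs. Christoph, Hunter and Sudakov~\cite[Theorem~1.7]{CHS} proved that toughness $\omega(\log^3n)$ gives a cycle of length $(1-o(1))n$, and the preprint~\cite{Proof} announces a proof of Chv\'atal's conjecture. Our main result shows that the hoped-for strengthening of the factor theorem is asymptotically true at polylogarithmic toughness. The proof does not use~\cite{Proof}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every non-complete $t$-tough graph on $n$ vertices with $t\geq\log^Cn$ contains $t/2-O(t^{49/50})$ edge-disjoint Hamilton cycles.
\end{theorem}

The following example shows that $1/2$ is optimal. For integers $t\geq2$ and $N\geq t^3$, take $N$ disjoint copies of $K_t$, join their union to a copy of $K_{tN}$ by a perfect matching, and add $t$ universal vertices. A separating set contains the universal vertices. For each component that misses the large clique, it also contains an end of each of the corresponding $t$ matching edges. Hence the graph is $t$-tough. Every Hamilton cycle uses at least $2N-2t$ of the $tN$ matching edges, so there are at most $\lfloor t/2\rfloor$ edge-disjoint ones.

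\subsection{Random subgraphs}
Let $G(q)$ be obtained from $G$ by keeping each edge independently with probability $q$, and let $V_p$ contain each vertex independently with probability $p$. Theorem~\ref{thm:main} is the case $q=1$ of the following.

\begin{theorem}\label{thm:edge}
There is an absolute constant $C$ such that, if $G$ is non-complete and $t$-tough and $qt\geq\log^Cn$, then with high probability $G(q)$ contains $qt/2-O((qt)^{49/50})$ edge-disjoint Hamilton cycles.
\end{theorem}

For vertex sampling, Christoph, Hunter and Sudakov~\cite[Theorem~1.2]{CHS} showed that $G[V_p]$ is $\Omega(p^2t)$-tough with high probability when $G$ is $t$-tough and $p^2t=\omega(\log n)$. Belgi and Nutov~\cite{BN} later found the sharp constant in a related problem, on connectivity under edge sampling. We obtain the sharp constant for toughness under vertex sampling.

\begin{theorem}\label{thm:vertex}
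Fix $0<\eta<1$. If $G$ is $t$-tough and $p^2t=\omega(\log^3n)$, then with high probability $G[V_p]$ is $(1-\eta)p^2t$-tough.
\end{theorem}

\begin{corollary}\label{cor:both}
There is an absolute constant $C$ such that, if $G$ is non-complete and $t$-tough and $p^2qt\geq\log^Cn$, then with high probability $G(q)[V_p]$ contains $(1/2-o(1))p^2qt$ edge-disjoint Hamilton cycles.
\end{corollary}

The example above shows that all these leading constants are optimal, since each of its matching edges survives with probability $p^2q$.

\section{Framework and notation}\label{sec:notation}
The graph $G$ has vertex set $V$, the number $n=|V|$ is large, and $\log$ has base $2$. An event is \emph{very likely} if its probability is $1-n^{-\omega(1)}$. The symbols $\tO,\tOm,\tTh$ hide powers of $\log n$ whose exponents are absolute, and in particular do not depend on $C$. A \emph{linear forest} is a disjoint union of paths, and its \emph{ends} are its vertices of degree less than $2$. A non-complete $t$-tough graph has minimum degree at least $2t$, and satisfies
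\begin{equation}\label{eq:exp}
|N_G(I)|\geq t|I|\qquad\text{for every independent set }I.
\end{equation}

We first outline the proof of Theorem~\ref{thm:main}. We split a regular spanning subgraph into about $t/2$ linear forests, and complete each of them to a Hamilton cycle with few further edges. This scheme is familiar from random graphs~\cite{FKL}. The difficulty here is that a tough graph may have many edge cuts of size $t$, and a typical cycle in the packing can cross such a cut only twice. So we cannot give each forest its own highly connected random subgraph of the kind used in~\cite{CHS}.

Instead we treat local and global connections separately. In Section~\ref{sec:cores} we find disjoint non-bipartite expanders, called \emph{cores}, towards which every other vertex has many short paths. In Section~\ref{sec:links} we find paths between cores which form $(1-o(1))t$ edge-disjoint spanning trees on the set of cores. Each forest receives two of these trees. In Section~\ref{sec:complete} we move all its ends into cores, use one tree for connectivity and the other to correct parities, and close the cycle inside the cores. The use of two trees goes back to Jaeger's work on spanning Eulerian subgraphs~\cite{Jae}.

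Besides the theorems of Hall and K\H{o}nig and the inequalities of Chernoff and Cheeger, we use the following results.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T:factor} If $t$ is a positive even integer, every non-complete $t$-tough graph has a $t$-regular spanning subgraph~\cite{EJKS}.
\item\label{T:la} The edges of a graph of maximum degree $\Delta$ can be partitioned into $\Delta/2+O(\Delta^{2/3})$ linear forests~\cite{FFJ}.
\item\label{T:trees} In a multigraph on $N$ vertices, the unions of $k$ forests are the independent sets of a matroid. Its rank function is $r(A)=\min_{\cP}\{e_A(\cP)+k(N-|\cP|)\}$, where $\cP$ ranges over vertex partitions and $e_A(\cP)$ counts the edges of $A$ between distinct parts. In particular, there are $k$ edge-disjoint spanning trees if and only if every $\cP$ is crossed by at least $k(|\cP|-1)$ edges~\cite[Chapters~42 and~51]{Sch}.
\item\label{T:cuts} A $\lambda$-edge-connected multigraph on at most $n$ vertices has $n^{O(s/\lambda)}$ cuts of size at most $s$~\cite{Kar}.
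\item\label{T:read} Let $Z$ be a sum of indicators which are functions of independent variables, each variable affecting at most $r$ indicators. Then $\mathbb P(Z\leq(1-\eta)\mathbb EZ)\leq\exp(-\eta^2\mathbb EZ/(2r))$ for $0<\eta<1$~\cite{GLSS}.
\item\label{T:matrix} Let $Z_i$ be independent symmetric random matrices of order at most $n$, with mean zero, $\|Z_i\|\leq R$ and $\|\sum\mathbb EZ_i^2\|\leq\sigma^2$. Then very likely $\|\sum Z_i\|=\tO(\sigma+R)$~\cite{Tro}.
\item\label{T:lll} Suppose that finitely many events have probability at most $1/8$ each, and that the probabilities of the neighbors of any event in a dependency graph sum to at most $1/4$. Then with positive probability none of them occurs~\cite{MR}.
\end{enumerate}

\section{Sharp subsampling of tough graphs}
In this section we prove Theorem~\ref{thm:vertex}. As in~\cite{BN}, we describe a separation through its trace on a small random set. The constant comes from the following lemma. Write $\tau(K)$ for the vertex cover number of a graph $K$. We allow loops, and a cover must contain every vertex with a loop.

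\begin{lemma}\label{lem:cover}
For every graph $K$, the variable $\tau(K[V_p])$ stochastically dominates $\operatorname{Bin}(\tau(K),p^2)$.
\end{lemma}
\begin{proof}
Deleting a vertex lowers $\tau$ by one if the vertex lies in a minimum cover, and leaves $\tau$ unchanged otherwise. By a lemma of Hajnal~\cite{Haj}, the intersection and the union of all maximum independent sets of a loopless graph have sizes summing to at least $2\alpha$, where $\alpha$ is the independence number. If there are $N$ vertices, it follows that at most $N-(2\alpha-N)=2\tau$ of them lie in a minimum cover. The bound $2\tau$ persists with loops, as one sees by removing the looped vertices first.

Now delete the vertices of $K$ at independent exponential times of rate $1$. The cover number falls in unit steps, at a rate at most twice its current value. It can therefore be coupled to stay above the chain which starts at $\tau(K)$ and moves from $j$ to $j-1$ at rate $2j$. At time $\ln(1/p)$ the surviving set has the law of $V_p$, and the chain has law $\operatorname{Bin}(\tau(K),p^2)$.
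\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
We may assume that $G$ is not complete. Put $\mu=p^2t$ and $\theta=\eta^2/(100\log n)$, and let $U$ contain each vertex of $V_p$ independently with probability $\theta$. By~\cite[Theorem~1.2]{CHS}, with high probability $G[U]$ is $\Omega(\theta^2\mu)$-tough. By \eqref{eq:exp}, Chernoff's inequality and a union bound, with high probability every independent set $I$ has at least $\theta pt|I|/2$ neighbors in $U$. Call $U$ \emph{good} if both statements hold.

Fix a good $U$ and $k\geq2$. A \emph{$k$-fingerprint} is a set $Z=(U\setminus S')\cup Y$ with $S'\subseteq U$, $|S'|\leq2\theta\mu k$ and $|Y|\leq4k$, together with a surjective labelling $Z\to[k]$ which is constant on components of $G[Z]$. The toughness of $G[U]$ shows that $G[Z]$ has $O(k/\theta)$ components. So the number of $k$-fingerprints is at most
\[
n^{2\theta\mu k+O(k/\theta)}\leq e^{\eta^2\mu k/20}.
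\]
Given a fingerprint, give label $i$ to each vertex outside $Z$ which has a neighbor in $Z$ and all of whose neighbors in $Z$ have label $i$. Let $K$ consist of the edges of $G$ between differently labelled vertices, and a loop at every unlabelled vertex. The vertices of $Z$ are isolated in $K$, so deleting a minimum cover of $K$ from $G$ leaves at least $k$ components. Thus $\tau(K)\geq tk$.

Given $U$, the set $V_p$ stochastically dominates $V_{(1-\theta)p}$. Lemma~\ref{lem:cover} and Chernoff's inequality show that
\begin{equation}\label{eq:smallcover}
\tau(K[V_p])<(1-\eta)\mu k
\end{equation}
has conditional probability at most $e^{-\eta^2\mu k/8}$. Summing over $k$ and all fingerprints, the probability that $U$ is good and some fingerprint satisfies \eqref{eq:smallcover} is $o(1)$.

Conversely, fix an outcome of $V_p$ and a set $S\subseteq V_p$ such that $G[V_p]-S$ has $k\geq2$ components and $|S|<(1-\eta)\mu k$. With conditional probability at least $1/2$, the set $S'=S\cap U$ has size at most $2\theta\mu k$. Suppose that this happens and that $U$ is good. Among the vertices of $V_p\setminus(S\cup U)$ with no neighbor in $U\setminus S$, take a maximal independent set $Y$. Then $N_G(Y)\cap U\subseteq S'$, so $|Y|\leq4k$.

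The set $Z=(U\setminus S')\cup Y$ dominates $G[V_p]-S$. Labelling it by the components of that graph gives a $k$-fingerprint, for which every vertex of $V_p\setminus S$ receives the label of its component. Hence $S$ covers $K[V_p]$, and \eqref{eq:smallcover} holds. So outcomes of $V_p$ admitting such a set $S$ have total probability $o(1)$.
\end{proof}

\section{Expanding cores in tough graphs}\label{sec:cores}
We turn to Theorem~\ref{thm:edge}. After lowering $t$ by less than $2$, we may assume that it is an even integer. Fix a $t$-regular spanning subgraph $H$ by \ref{T:factor}, and set
\[
d=qt,\qquad x=\lfloor d^{1/50}\rfloor,\qquad\gamma=\log^{-5}n.
\]
Note that $t\geq d\geq x^{50}$. We choose $C$ so large that every quantity $\tO(1)$ below is at most $x^{1/10}$.

\begin{definition}
A graph without isolated vertices has \emph{gap} at least $\gamma$ if all but one of the eigenvalues of its normalized adjacency matrix have absolute value at most $1-\gamma$. A \emph{core} is a subgraph of $G$ with gap at least $\gamma$ and all degrees between $\gamma t$ and $t$.
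\end{definition}

\begin{lemma}\label{lem:core}
If $\emptyset\neq Y\subseteq V$ and $\alpha(G[Y])\leq|Y|\log^2n/t$, then $G[Y]$ contains a core.
\end{lemma}
\begin{proof}
Call a cycle \emph{short} if its length is at most $\ell=3\log n$. A graph on $N\leq n$ vertices with no short odd cycle has an independent set of size at least $N/4$. Indeed, the balls around any vertex satisfy $|B_{r+1}|\leq2|B_r|$ for some $r\leq\log n$, and $B_r$ induces a bipartite graph. Take its larger side, delete $B_{r+1}$ and repeat.

Put $a=\lfloor t/(20\log^2n)\rfloor$. Let $\mathcal O$ be a maximal family of edge-disjoint short odd cycles in $G[Y]$, with at most $a$ through each vertex. Suppose that at least half the vertices lie on fewer than $a$ cycles. The unused edges among them contain no short odd cycle, so at least $|Y|/8$ vertices span only used edges. Then $\alpha(G[Y])\geq|Y|/(8(2a+1))$, a contradiction. Therefore $|\mathcal O|\geq a|Y|/(2\ell)$.

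Let $c(U)$ count the cycles of $\mathcal O$ inside $U$. Choose $U\subseteq Y$ with $|U|\geq2$ to maximize $\sigma=c(U)/(|U|\log|U|)$, so that $\sigma\geq a/(6\log^2n)$. Let $X$ be the graph on $U$ formed by these cycles. If $U=A\sqcup A'$ with $1\leq|A|\leq|A'|$, then
\[
e_X(A,A')\geq c(U)-c(A)-c(A')\geq\sigma|A|\log(|U|/|A|)\geq\sigma|A|.
\]
So the degrees of $X$ lie between $\sigma\geq\gamma t$ and $2a\leq t$, and its conductance is at least $1/(12\log^2n)$. By Cheeger's inequality, its second eigenvalue is at most $1-\gamma$.

For the smallest eigenvalue, let $f\colon U\to\mathbb R$. If $v$ lies on a short odd cycle $O$, then $2f(v)$ is an alternating sum of the numbers $f(y)+f(z)$ with $yz\in E(O)$. Hence $4f(v)^2\leq\ell\sum_{yz\in E(O)}(f(y)+f(z))^2$. Summing over the cycles forming $X$ and over their vertices gives
\[
2\sum_{v\in U}d_X(v)f(v)^2\leq\ell^2\sum_{yz\in E(X)}(f(y)+f(z))^2.
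\]
Thus the smallest eigenvalue is at least $-1+2/\ell^2\geq-1+\gamma$.
\end{proof}

Fix a maximal family of vertex-disjoint cores. From now on the word core refers to its members. Let $W$ be the set of vertices in no core. The next lemma leads these vertices towards the cores, and shows in particular that the family is non-empty.

\begin{lemma}\label{lem:descent}
There are a height function $h\colon V\to\mathbb Z\cap[0,\log n+1]$, vanishing exactly outside $W$, and an orientation $\vec D$ of a subgraph of $G$, with the following properties. Every arc goes to a vertex of smaller height, every vertex of $W$ has outdegree $t/2$, and all indegrees are at most $t/\log n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:core}, each non-empty $Y\subseteq W$ contains an independent set of size more than $|Y|\log^2n/t$. Removing such sets repeatedly partitions $W$ into at most $t/\log n$ independent sets. By \eqref{eq:exp} and Hall's theorem, the vertices of each set are the centers of disjoint stars with $t$ leaves. Direct all these stars away from their centers. The outdegrees on $W$ are $t$, and all indegrees are at most $t/\log n$.

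Let $W_1=W$, and let $W_{j+1}$ consist of the vertices of $W_j$ with more than $t/2$ outneighbors in $W_j$. Counting arcs gives $|W_{j+1}|\leq|W_j|/2$. For $w\in W$ set $h(w)=\max\{j:w\in W_j\}$, and keep $t/2$ arcs from $w$ to vertices outside $W_{h(w)}$.
\end{proof}

\section{Packing trees on the cores}\label{sec:links}
This section constructs the connections between cores. No constant factor can be lost here. We begin with a tree packing of small maximum degree, found by a local search in the style of F\"urer and Raghavachari~\cite{FR}. For a partition $\cQ$ of $V$, let $J/\cQ$ be the multigraph obtained from $J$ by identifying the vertices of each part. Put $t'=\lfloor t/(1+4/(\gamma^2t))\rfloor=t-\tO(1)$.

\begin{lemma}\label{lem:skeleton}
Let $\cQ$ be a partition of $V$ into parts of size at least $\gamma t$. There is $J\subseteq G$ with maximum degree $\tO(1)$ such that $J/\cQ$ is the union of $t'$ edge-disjoint spanning trees.
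\end{lemma}
\begin{proof}
Let $S\subseteq V$, let $\cP$ be a coarsening of $\cQ$, and let $e$ count the edges of $G-S$ crossing $\cP$. All but at most $2|S|/(\gamma t)$ parts of $\cP$ have at least $\gamma t/2$ vertices outside $S$. Pick one such vertex at random from each of these parts. The chosen vertices span at most $4e/(\gamma t)^2$ edges in expectation. Hence $G-S$ has an independent set $I$, with at most one vertex in each part, such that
\[
|I|\geq|\cP|-\frac{2|S|}{\gamma t}-\frac{4e}{(\gamma t)^2}.
\]
Delete $S$, and delete from each of the $e$ crossing edges an end outside $I$. This puts the vertices of $I$ in distinct components, so $|S|+e\geq t(|I|-1)$. With $K=1+2/\gamma$, it follows that $e+K|S|\geq t'(|\cP|-1)$. By \ref{T:trees}, the matroid of unions of $t'$ forests in $G/\cQ$ satisfies
\begin{equation}\label{eq:rank}
r(E(G-S))\geq t'(|\cQ|-1)-K|S|.
\end{equation}
Taking $S=\emptyset$ shows that its bases are unions of $t'$ disjoint spanning trees.

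Choose a base $J$ minimizing $\sum_v3^{d_J(v)}$, and let $S_i=\{v:d_J(v)\geq i\}$. Every edge of $G-S_{i-2}$ is spanned by the edges of $J-S_i$. Otherwise it could replace an edge of $J$ meeting $S_i$, changing the sum by at most $4\cdot3^{i-3}-2\cdot3^{i-1}<0$. At least $i|S_i|/2$ edges of $J$ meet $S_i$, so \eqref{eq:rank} gives $i|S_i|/2\leq K|S_{i-2}|$. Thus $|S_i|\leq|S_{i-2}|/2$ for $i\geq4K$, and $\Delta(J)=O(K+\log n)$.
\end{proof}

A \emph{link} is a path with ends in distinct cores and interior in $W$. We regard it as an edge between these two cores, so that we may speak of a \emph{spanning tree of links}. If there is just one core, such a tree is empty. A set $L\subseteq V$ is \emph{sparse} if
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} each vertex has at most $t/x^{11}$ neighbors in $L$ in the undirected union of $H$, $\vec D$ and the cores;
\item\label{S2} $|N_G(I)\setminus L|\geq t|I|/2$ for every independent set $I$ of $G$.
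\end{enumerate}

We will build the Hamilton cycles in $B$ \emph{batches} of $m$ cycles, where
\[
B=x^{12},\qquad m=\lfloor(1-4/x)d/(2B)\rfloor.
\]
Let $G_1$ and $G_2$ be independent copies of $G(q/x)$ and $G((1-1/x)q)$, coupled so that $G_1\cup G_2\subseteq G(q)$.

\begin{lemma}\label{lem:links}
Very likely, one can find a set $E_0$ of edges, of maximum degree at most $x^3$ and containing no core edge, and families $\cL_1,\ldots,\cL_B$ of links in $E_0\cap(G_1\cup G_2)$, without exposing $G_2$ outside $E_0$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item All the links, over all families, are edge-disjoint.
\item Each $\cL_\beta$ consists of vertex-disjoint links and contains $2m$ disjoint spanning trees.
\item The vertex set $L_\beta$ of each $\cL_\beta$ is sparse, and each vertex lies in at most $x^2$ of these sets.
\end{enumerate}
\end{lemma}
\begin{proof}
Expose $G_1$. Very likely, in $\vec D\cap G_1$ the outdegrees on $W$ are at least $\lceil d/(4x)\rceil$, and all indegrees are at most this number. Keep exactly this many arcs out of each vertex of $W$. K\H{o}nig's edge-coloring theorem gives $x^2$ disjoint sets of arcs, each defining an injection $W\to V$. The $j$th set partitions $V$ into directed paths on $O(\log n)$ vertices, which we call \emph{strings of type $j$}. The last vertex of a string lies in a core, and its other vertices, if any, lie in $W$.

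Let $\cQ_j$ group the vertices according to the core in which their string of type $j$ ends, and let $J_j$ be given by Lemma~\ref{lem:skeleton}. Let $E_0$ consist of the edges of all strings and all $J_j$. It has maximum degree $\tO(x^2)$ and contains no core edge.

A \emph{candidate} is a pair $(e,j)$ with $e\in E(J_j)$. Following the strings of type $j$ from both ends of $e$ gives a link $P(e,j)$ on $O(\log n)$ vertices. Each vertex lies on $\tO(1)$ such links of any one type.

Divide the batches equally among the $x^2$ types. Expose $G_2$ on $E_0$, and assign each edge found there to an independent uniformly random batch. A candidate $(e,j)$ is \emph{active} if $e$ is assigned to a batch of type $j$. Say that $(e',j')$ \emph{threatens} $(e,j)$ if $e'\neq e$ and
\begin{itemize}
\item $j'=j$ and the two links share a vertex, or
\item $e$ is an edge of $P(e',j')$.
\end{itemize}
For a batch $\beta$ of type $j$, let $\cL_\beta$ contain $P(e,j)$ whenever $e$ is assigned to $\beta$ and no active candidate threatens $(e,j)$. Chosen links of the same type are vertex-disjoint, so each vertex lies in at most $x^2$ sets $L_\beta$. Strings of different types are edge-disjoint. Hence an edge common to chosen links $P(e,j)$ and $P(e',j')$ with $j\neq j'$ would be $e$ or $e'$. Since $e\neq e'$, the second kind of threat excludes this. This proves (a).

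Fix a batch $\beta$ of type $j$. An edge lies on strings of at most one type, so each candidate is threatened by $\tO(1)$ others, each active with probability at most $x^{-2}$. For $e\in E(J_j)$ we get
\[
\mathbb P\bigl(P(e,j)\in\cL_\beta\bigr)\geq(1-2/x)q/B.
\]
The presence and assignment of one edge $e'$ affect $\tO(x^2)$ of these events: $\tO(1)$ through threats of the first kind, and $O(\log n)$ for each $j'$ through threats of the second kind. By \ref{T:read}, a cut of $J_j/\cQ_j$ with $s\geq t'$ edges is crossed by at least $(1-3/x)sq/B$ links of $\cL_\beta$, except with probability
\[
\exp\bigl(-\tOm(sq/(x^4B))\bigr)\leq\exp(-x^{33}s/t).
\]
By \ref{T:cuts}, very likely this holds for all cuts. The number of edges crossing a partition is half the sum of the cuts around its parts. So a partition of the cores into $c$ parts is crossed by at least $(1-3/x)qt'(c-1)/B\geq2m(c-1)$ links of $\cL_\beta$. Now \ref{T:trees} gives (b).

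Finally, fix a set $A$ of at most $3ut$ vertices, where $u\geq1$. It meets $\tO(ut)$ links $P(e,j)$. Each has $O(\log n)$ vertices, and their edges $e$ are assigned to $\beta$ independently with probability at most $x^{-12}$. Hence
\[
\mathbb P\bigl(|A\cap L_\beta|>ut/x^{11}\bigr)\leq\exp\bigl(-\tOm(ut/x^{11})\bigr)\leq e^{-ux}.
\]
Apply this with $u=1$ to the neighborhoods in \ref{S1}. For each independent set $I$, apply it with $u=|I|$ to a fixed set of $t|I|$ neighbors of $I$. A union bound completes the proof of (c).
\end{proof}

\section{Completing a linear forest}\label{sec:complete}
We next show that two spanning trees of links and a very sparse random subgraph suffice to complete one Hamilton cycle. Throughout this section we fix $E_0$ as in Lemma~\ref{lem:links}, a sparse set $L$, and two spanning trees $\cT_1,\cT_2$ of links. All their links are vertex-disjoint and lie inside $L$.

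Let $\Gamma$ contain each edge of $G-E_0$ independently with probability $\rho$. Independently of $\Gamma$ and of each other, the vertices outside $L$ are placed in at most one of $U_0,U_1,U_2,U_3$, with probability $p_i$ for $U_i$. Here
\[
\rho=x^9/(3t),\qquad p_i=x^{i-8},\qquad\text{so that}\qquad\rho p_it=x^{i+1}/3.
\]
Write $U=U_0\cup U_1\cup U_2\cup U_3$.

\begin{proposition}\label{prop:complete}
Very likely, every linear forest $F$ in $G-(U\cup L)$ extends to a Hamilton cycle of $G$ whose other edges lie in $\Gamma$ or on the links of $\cT_1\cup\cT_2$.
\end{proposition}

\subsection{Connecting inside a core}
By \ref{S1} and Chernoff's inequality, very likely every vertex $v$ of every core $X$ satisfies
\begin{equation}\label{eq:deg}
d_{X\cap\Gamma}(v,U_i)=(1+o(\gamma))\rho p_id_X(v)=\tTh(x^{i+1})\qquad(0\leq i\leq3).
\end{equation}
The gap survives as well.

\begin{lemma}\label{lem:gap}
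Very likely, for every core $X$ and $i\in\{1,2,3\}$, the subgraph $X_i$ of $X\cap\Gamma$ induced by $U_i\cap V(X)$ has gap at least $\gamma/2$.
\end{lemma}
\begin{proof}
Write $p=p_i$ and $S=U_i\cap V(X)$, and let $M[S]$ denote the principal submatrix of $M$ on $S$. Let $A$ and $D$ be the adjacency and degree matrices of $X$. Then $N=D^{-1/2}AD^{-1/2}=uu^{\mathsf T}+N_0$, where $u$ is the top unit eigenvector and $\|N_0\|\leq1-\gamma$. Let $|N_0|=(N_0^2)^{1/2}$, and let $w_v$ be the columns of $|N_0|^{1/2}$. Then $\sum_vw_vw_v^{\mathsf T}=|N_0|$ and
\[
\|w_v\|^2=|N_0|_{vv}\leq\sqrt{(N_0^2)_{vv}}\leq\sqrt{(N^2)_{vv}}\leq(\gamma t)^{-1/2}\leq x^{-24}.
\]
The matrix $\sum_{v\in S}w_vw_v^{\mathsf T}$ has mean at most $p|N_0|$ in the semidefinite order. Apply \ref{T:matrix} to its centered summands, with $R=x^{-24}$ and $\sigma^2=pR$. Very likely its norm is at most $(1-\gamma+o(\gamma))p$. The Gram matrix $|N_0|[S]$ has the same norm. As $-|N_0|\preceq N_0\preceq|N_0|$, the bound also holds for $\|N_0[S]\|$.

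Very likely $X[S]$ has maximum degree at most $2pt$. Let $A'$ be the adjacency matrix of $X_i$. Given $S$, a second application of \ref{T:matrix}, with one summand per edge, gives $\|A'-\rho A[S]\|=\tO(\sqrt{\rho pt})=o(\gamma^2\rho pt)$. Consequently
\[
(\rho p)^{-1}D[S]^{-1/2}A'D[S]^{-1/2}
\]
is a rank-one matrix plus a matrix of norm at most $1-\gamma+o(\gamma)$. By \eqref{eq:deg}, the normalized adjacency matrix of $X_i$ is obtained from it by multiplying on both sides by a diagonal matrix with entries $1+o(\gamma)$. Its second singular value is therefore at most $1-\gamma/2$.
\end{proof}

We turn the gap into disjoint paths by random walks. For related work on Hamilton cycles in weak expanders, see Brada\v{c} and Janzer~\cite{BJ}. Let $\ell_0=\lceil\log^7n\rceil$.

\begin{lemma}\label{lem:connect}
Assume \eqref{eq:deg} and the conclusion of Lemma~\ref{lem:gap}. Let $X$ be a core and $i\in\{1,2,3\}$. Take any family of mutually disjoint pairs $(u,v)$ in $V(X)\cap(U_0\cup\dots\cup U_{i-1})$, where $u=v$ is allowed. Then $X_i$ contains vertex-disjoint paths on $4\ell_0$ vertices, one for each pair, leading from a $\Gamma$-neighbor of $u$ to a $\Gamma$-neighbor of $v$.
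\end{lemma}
\begin{proof}
Let $P$ and $\pi$ be the transition matrix and stationary distribution of the random walk on $X_i$. For $j\geq\ell_0$ and all $y,z$, the gap gives $|P^j(y,z)/\pi(z)-1|\leq n^2(1-\gamma/2)^j\leq1/2$.

Put $\ell=4\ell_0-1$. For a pair $(u,v)$, choose $y_0$ and $y_\ell$ independently and uniformly among the $(X\cap\Gamma)$-neighbors in $U_i$ of $u$ and of $v$, respectively. Let $y_0,\ldots,y_\ell$ be a random walk conditioned on these ends. Suppose that $b-a\geq\ell_0$, and compare the joint law of $(y_0,\ldots,y_a)$ and $(y_\ell,\ldots,y_b)$ with that of two independent unconditioned walks from $y_0$ and $y_\ell$. By reversibility, the ratio of the two laws is
\begin{equation}\label{eq:bridge}
\frac{P^{b-a}(y_a,y_b)/\pi(y_b)}{P^\ell(y_0,y_\ell)/\pi(y_\ell)}\leq3.
\end{equation}
For any $j<k$, one of the intervals $[0,j]$, $[j,k]$, $[k,\ell]$ has length at least $\ell_0$. Take it as $[a,b]$. Each step of the unconditioned walks, including the initial choice, is uniform among $\tOm(x^2)$ vertices. So $\mathbb P(y_j=y_k)=\tO(x^{-2})$, and our walk is a path with probability at least $1/2$. Condition on this event, and do the same independently for every pair.

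By \eqref{eq:deg}, the sum over all pairs of the initial distributions of $y_0$ and $y_\ell$ gives mass $\tO(1/x)$ to each vertex. This stays true after any number of unconditioned steps, since the degree measure is stationary and the degrees differ by a factor $\tO(1)$. By \eqref{eq:bridge}, applied with $[a,b]=[0,j]$ or $[j,\ell]$ for each position $j$, the expected number of our paths through any vertex is $\tO(1/x)$. Thus, for each path, the probabilities that it meets the other paths sum to $\tO(1/x)$. Applying \ref{T:lll} to the events that two given paths meet finishes the proof.
\end{proof}

\subsection{Moving the ends into the cores}
As observed in~\cite{CHS}, the ends of a maximal linear forest span only a matching, so toughness gives them many neighbors. We need this inside $\Gamma$.

\begin{lemma}\label{lem:hall}
Very likely the following hold.
\begin{enumerate}[label=(\alph*)]
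\item Every independent set $I$ of $\Gamma$ has at least $12|I|$ neighbors in $U_0$ in the graph $\Gamma$.
\item Every $A\subseteq W\cap(U_0\cup L)$ has at least $6|A|$ outneighbors in $U_0$ in $\vec D\cap\Gamma$.
\item Every $A\subseteq L\setminus W$ has at least $6|A|$ neighbors in $U_0$ along core edges of $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By a union bound, very likely every set $I$ spanning more than $|I|\log^2n/\rho$ edges of $G-E_0$ spans an edge of $\Gamma$. Greedy coloring then shows that each independent set of $\Gamma$ induces a subgraph of $G$ with chromatic number at most $\chi:=3\log^2n/\rho=o(t)$.

Fix any set $I$ for which $G[I]$ has chromatic number at most $\chi$. By \ref{S2} and Hall's theorem, the vertices of each color class are the centers of disjoint stars with $t/2$ leaves outside $L$. Discard the star edges in $E_0$ and those whose leaf lies in $I$, at most $(x^3+\chi)|I|$ in all. This leaves at least $t|I|/4$ edges between $I$ and $V\setminus(I\cup L)$, and each vertex $v$ of the latter set meets $a_v\leq\chi$ of them. Independently for different $v$, the probability that $v\in U_0$ and one of these edges lies in $\Gamma$ is at least
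\[
p_0(1-e^{-\rho a_v})\geq p_0a_v/(2\chi).
\]
These probabilities sum to at least $p_0t|I|/(8\chi)=\tOm(x|I|)$. Chernoff's inequality and a union bound over $I$ prove (a).

For (b), \ref{S1} and Chernoff's inequality show that very likely, in $\vec D\cap\Gamma$, every vertex of $W$ has at least $x/8$ outneighbors in $U_0$, while every vertex has $O(x/\log n)$ inneighbors in $U_0\cup L$. For (c), very likely each core vertex has $\tOm(x)$ neighbors in $U_0$ and at most $\log^2n$ neighbors in $L$ along core edges of $\Gamma$. Both statements follow by double counting.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
Assume the conclusions of Lemmas~\ref{lem:connect} and~\ref{lem:hall}, and let $R=(U_0\cup U_1)\setminus W$.

\smallskip\noindent\emph{Absorbers.}
We use the usual absorber built from an odd cycle; see~\cite{KO,Mon}. Put $l=2\ell_0$. Apply Lemma~\ref{lem:connect} in every core, with $i=2$, to the pairs $(v,v)$ with $v\in R$. For each $v$ this gives a cycle $va_1\ldots a_lb_l\ldots b_1v$ in $\Gamma$. Apply the lemma again, with $i=3$, to join $a_{j+1}$ to $b_j$ by a path $P_j$ for all $j<l$ and all these cycles. As $l$ is even, the two paths
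\begin{align*}
Q_v&=a_1a_2\,P_1\,b_1b_2\,P_2\,a_3a_4\cdots a_l\,P_{l-1}\,b_{l-1}b_l,\\
Q_v'&=a_1vb_1\,P_1\,a_2a_3\,P_2\,b_2b_3\cdots b_{l-1}\,P_{l-1}\,a_lb_l
\end{align*}
have the same ends, and $V(Q'_v)=V(Q_v)\cup\{v\}$. The paths $Q_v$ are disjoint and lie in $U_2\cup U_3$.

\smallskip\noindent\emph{Children.}
Let $V'$ consist of the vertices outside $R\cup U_0$ which lie on no link of $\cT_1\cup\cT_2$. Together, $F$ and the paths $Q_v$ form a linear forest on $V'$, possibly with isolated vertices. Add edges of $\Gamma[V']$ for as long as it remains a linear forest, and call the result $F'$. An edge of $\Gamma$ between ends of $F'$ must join the two ends of one path. So any set of ends has a subset of at least half its size which is independent in $\Gamma$.

We define three disjoint classes of \emph{sources}, each source having admissible neighbors in $U_0$:
\begin{itemize}
\item the ends of $F'$, with all their $\Gamma$-neighbors in $U_0$;
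\item the vertices of $W$ lying in $U_0$ or on a link of $\cT_1\cup\cT_2$, with their outneighbors in $U_0$ in $\vec D\cap\Gamma$;
\item the ends of the links of $\cT_1\cup\cT_2$, with their neighbors in $U_0$ along core edges of $\Gamma$.
\end{itemize}
By Lemma~\ref{lem:hall}, any $s$ sources of one class have at least $6s$ admissible neighbors. So any $s$ sources have at least $2s$. By Hall's theorem we can give each source two admissible neighbors, its \emph{children}, so that no vertex is a child of two sources.

\smallskip\noindent\emph{Paths ending in the cores.}
Start with $F'$, viewed as a graph on $V$. Add all edges of the links of $\cT_1$. For each link of $\cT_2$, number its edges in order, and add either all odd-numbered or all even-numbered edges. This choice will be specified below. We have a linear forest.

Now process the sources outside $U_0$, and then those in $U_0$ in order of decreasing height. If a source has degree $2-j$ when it is processed, join it to its first $j$ children. A child has only one parent and, if it is a source, is processed after that parent. Hence each new edge goes to a previously isolated vertex, and we end with a linear forest $F''$. Every vertex outside $R$ has degree $2$ in $F''$, and the vertices of $U_1\setminus W$ are isolated. The vertices of degree $1$, which we call \emph{terminals}, lie in $U_0\setminus W$.

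Consider the effect of changing the choice on one link of $\cT_2$. Its interior vertices have degree $1$ before processing under either choice. Each of its two ends uses one child more or one child fewer. That child lies in the same core as the end, and is not a source. So the parity of the number of terminals changes in exactly the two cores joined by the link. The total number of terminals is even and $\cT_2$ is a spanning tree. Working inwards from its leaves, we can make the choices so that every core contains an even number of terminals.

\smallskip\noindent\emph{Closing the cycle.}
Form a multigraph on the cores with one edge, possibly a loop, for each non-trivial path of $F''$, joining the cores that contain its terminals. All degrees are even. Each link of $\cT_1$ was extended by one core edge at each end, so the multigraph is connected. An Euler tour pairs up the terminals within each core. Join these pairs by Lemma~\ref{lem:connect} with $i=1$.

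We obtain a single cycle which covers $V\setminus R$ and contains $F$ and every $Q_v$. Replacing $Q_v$ by $Q'_v$ for each uncovered $v\in R$ makes it a Hamilton cycle.
\end{proof}

\section{Edge-disjoint Hamilton cycles}
It remains to apply Proposition~\ref{prop:complete} to $Bm$ forests at once. The random graphs it needs are too dense to be mutually disjoint. However, an edge can be added to a forest only if both its endpoints have degree less than $2$ there, and we arrange that this is rare.

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Condition on an outcome of Lemma~\ref{lem:links}. Recall that $G_2$ is unexposed outside $E_0$. For each batch $\beta$, independently choose four random sets as in Section~\ref{sec:complete}, with $L=L_\beta$. Let $U^\beta$ be their union. A vertex outside $L_\beta$ lies in $U^\beta$ with probability $p_*=p_0+p_1+p_2+p_3=(1+o(1))x^{-5}$.

Independently place each edge of $G-E_0$ in at most one of the graphs $\Gamma^*,H_1,\ldots,H_B$. It goes to $\Gamma^*$ with probability $q/x$. If it belongs to $H$, it goes to each $H_\beta$ with probability $(1-2/x)q/B$. These probabilities sum to at most $(1-1/x)q$, so we may take all these graphs inside $G_2$.

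Put $k=(1-p_*)(1-2/x)d/B\geq x^{37}$. By \ref{S1} and Chernoff's inequality, very likely all degrees of every graph $H_\beta-(U^\beta\cup L_\beta)$ are $(1\pm3x^{-11})k$. By \ref{T:la}, each such graph splits into at most $(1+4x^{-11})k/2$ linear forests. Each of its vertices therefore has degree less than $2$ in at most $7x^{-11}k$ of them. There are at least $(1-3x^{-11})k/2\geq m$ forests. Keep $m$ from each batch, and call the resulting forests $F_1,\ldots,F_{Bm}$. Each index $i$ is allotted in advance two spanning trees from the family $\cL_\beta$ of its batch, with no link allotted twice.

Say that $i$ \emph{wants} an edge $uv$ if $u$ and $v$ both meet fewer than two edges of $F_i$. We count the indices wanting a given edge. Very likely any two vertices lie together in $U^\beta$ for at most $2x^2$ batches. At most $2x^2$ batches have $u$ or $v$ in $L_\beta$. In each other batch one of $u,v$ lies outside $U^\beta\cup L_\beta$, so at most $7x^{-11}k$ indices want $uv$. The total is at most
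\[
4x^2m+7x^{-11}kB\leq M:=3d/x^{10}.
\]

Independently for each edge of $\Gamma^*$, put it in $\Gamma_i$ with probability $1/M$ for every $i$, making these events mutually exclusive among the indices that want the edge. If one of the preceding very likely events fails, use independent choices instead. In either case, given all earlier choices, $\Gamma_i$ contains each edge of $\Gamma^*$ independently with probability $1/M$. So, for each fixed $i$, the graph $\Gamma_i$ is independent of the random vertex sets and contains each edge of $G-E_0$ independently with probability
\[
\frac{q}{xM}=\frac{x^9}{3t}=\rho.
\]

Proposition~\ref{prop:complete} applies to all linear forests simultaneously, so the dependence between $F_i$ and $\Gamma_i$ does no harm. By a union bound, very likely every $F_i$ extends to a Hamilton cycle using edges of $\Gamma_i$ and of its own links. This cycle can use an edge of $\Gamma_i$ only if $i$ wants it, so no edge of $\Gamma^*$ is used twice. The forests, the links and $\Gamma^*$ are mutually edge-disjoint. We have found
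\[
Bm\geq(1-4/x)d/2-B=d/2-O(d^{49/50})
\]
edge-disjoint Hamilton cycles in $G_1\cup G_2\subseteq G(q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:both}]
Fix a small $\eta>0$ and put $s=(1-\eta)p^2t$. Since $n>2t$, Theorem~\ref{thm:vertex} and Chernoff's inequality show that with high probability $G[V_p]$ is $s$-tough and has at least $2s+2$ vertices. If it is complete, delete one edge, which leaves it $s$-tough. Apply Theorem~\ref{thm:edge}, taking the constant $C$ in the corollary larger than the one there.
\end{proof}

\section{Concluding remarks}
Theorem~\ref{thm:main} falls short of the following statement, which the example in the introduction shows would be best possible for the number of cycles.

\begin{conjecture}
For all sufficiently large $k$, every non-complete $2k$-tough graph contains $k$ edge-disjoint Hamilton cycles.
\end{conjecture}

We prove it only up to the term $O(k^{49/50})$, and only for $k\geq\log^Cn$. We have not optimized the exponents, and our $C$ is much larger than the exponent $3$ needed in~\cite{CHS} for one almost spanning cycle. An exact result would have to use essentially every edge of a tight cut, which our random choice of links cannot do. Removing the dependence on $n$ would require a substitute for the connecting paths and absorbers of polylogarithmic length.

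The other main application in~\cite{CHS} concerns vertex-transitive graphs, where the analogous packing statement is false. Following Bryant and Dean~\cite{BD}, replace each edge of the Petersen graph by $r$ parallel edges. Then replace each vertex by a clique of order $3r$, whose vertices take one incident edge each. The result is connected and vertex-transitive, of degree $\Delta=3r$. The Petersen graph is not Hamiltonian, so a Hamilton cycle uses at least $11$ of the $15r$ edges between cliques. Hence there are at most $5\Delta/11$ edge-disjoint Hamilton cycles.

\end{document}
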